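\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{DT}{Diffraction Theorem}
\newtheorem*{WT}{Winding Theorem for waves}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Diffraction and winding for waves hitting a cuspidal singularity}
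\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that singularities of solutions of the wave equation propagate along broken geodesics on spaces with incomplete cusps, of any dimension and order, and on every compact real analytic surface with isolated singularities. There are two main results. 1.\ A singularity arriving at a tip leaves it without delay, along geodesics starting there, and no Sobolev regularity is lost. For cones this is the diffractive theorem of Melrose and Wunsch. 2.\ Unlike at a cone, the wave diffracted by a cusp is as singular as the direct wave, along its whole front. This is caused by geodesics winding around the tip. We deduce a Poisson relation and an observability estimate. The proofs use an approximate dilation field and weights vanishing to infinite order at the tip, so the several scales of the singularity need not be resolved.
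\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Grandjean and Grieser \cite{GrGr} describe the geodesics that start at a cuspidal singularity. Grieser and Lye describe those that pass close to it \cite{GrLy24}, and those that cross a thin neck degenerating to it \cite{GrLy25}. One motivation given in \cite{GrGr,GrLy24} is that singularities of waves travel along geodesics. This principle is a theorem on smooth manifolds and at cones, edges and corners. In this paper we prove it at cusps, and at a larger class of isolated singularities. Two examples in $\R^3$ are
\begin{equation}\label{eq:examples}
\Big\{x_1^2+\frac{x_2^2}{1-\delta^2}=z^{2k}\Big\},\qquad \{x_1^6+x_2^4=z^{12}\}.
\end{equation}
The first, with $k\ge2$ and $0\le\delta<1$, is the limit of the necks in \cite{GrLy25}. The second is more degenerate, since its cross sections flatten as $z\to0$.

Consider the wave emitted by a point source near the origin. Two things happen when its front reaches the origin:
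\begin{itemize}
\item Diffraction: The singularity leaves again at the same instant, and only along geodesics that start at the origin. Nothing singular stays behind.
\item Winding: The rays that narrowly miss the origin wind around it and accumulate on the diffracted front. They make this front as singular as the direct one.
\end{itemize}

\subsection{Main results}
\subsubsection{Setup}
Let $(M,g)$ be a connected Riemannian manifold without boundary, of dimension $n\ge2$, which is the union of a compact set and finitely many ends
\[E=(0,r_0)\times Y.\]
Here $Y$ is closed and connected, and the first coordinate $r$ tends to $0$ at infinity. We compactify each end by one point $p$, its \textbf{tip}, and call the result $\overline M$. We decrease $r_0$ whenever convenient. A tensor on $E$ is \textbf{tempered} if, in product coordinates, each derivative of its components is $O(r^{-N})$, with $N$ depending on the derivative.

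We call the tip \textbf{admissible} if there are a vector field $V$ on $E$ and $\lambda>0$ such that
\begin{enumerate}
\item[(T1)] $g$, $g^{-1}$ and $V$ are tempered;
\item[(T2)] $|\nabla r|$ is bounded above and away from zero, and $|V-r\nabla r|=o(r)$;
\item[(T3)] $\Lie_Vg\ge\lambda g$ and $\sup\Div V-\inf\Div V<\lambda$.
\end{enumerate}
All tips are assumed admissible. A tip is \textbf{thin} if the restriction of $g$ to $\{r\}\times Y$ is at most $o(r^2)$ times a fixed metric on $Y$. The model case is $g=dr^2+r^{2k}h$ with $V=r\partial_r$, which is thin for $k>1$.

We show in Appendix \ref{app} that the following are admissible.
\begin{enumerate}
\item[(a)] The cuspidal metrics of \cite{GrGr,GrLy25},
\begin{equation}\label{eq:cusp}
g=(1-z^\kappa S)\,dz^2+2z^{2k}\,dz\cdot b+z^{2k}h,
\end{equation}
where the function $S$, the one-form $b$ and the metric $h$ on $Y$ are smooth in $z\ge0$. We need neither $\kappa\ge 2k-2$ nor a Morse condition on $S$.
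\item[(b)] \emph{Every} end at an isolated singularity of a real analytic, or subanalytic, surface in $\R^N$, with the induced metric.
\item[(c)] Weighted homogeneous isolated singularities with sufficiently close weights, such as $z_0^{a_0}+\dots+z_m^{a_m}=0$ in $\mathbb C^{m+1}$ with $\max a_i<2\min a_i$.
\end{enumerate}

Let $\Delta\ge0$ be the Friedrichs Laplacian and $U(t)=e^{-it\sqrt\Delta}$. Let $\D^s$, $s\in\R$, be the Sobolev scale of $(1+\Delta)^{s/2}$, with union $\D^{-\infty}$ and intersection $\D^\infty$. Our \textbf{phase space} is the compact space
\[\PP=SM\sqcup\{\text{tips}\},\]
where $SM$ is the unit tangent bundle, identified with the cosphere bundle, and $(x,v)\to p$ means $x\to p$. For $f\in\D^{-\infty}$ and $s\in\R\cup\{\infty\}$ we define $\WF^s(f)\subset\PP$. Over $M$ it is the usual $H^s$ wave front set. A tip $p$ is not in $\WF^s(f)$ if $\varphi f\in\D^s$ for some smooth $\varphi$ which equals one near $p$ and is constant near the other tips.

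A \textbf{broken geodesic} is a continuous curve in $\PP$ that is at a tip for a discrete set of times and follows the geodesic flow in between. So it may arrive at a tip along one geodesic and leave along any other.

\subsubsection{Diffraction}
\begin{DT}[Rough version of Theorem \ref{thm:diff}]
For every $s\in\R\cup\{\infty\}$, the $H^s$ singularities of $U(t)f$ propagate along broken geodesics. In particular, if the wave is $H^s$ along all geodesics arriving at a tip at time $t_0$, then it is $H^s$ at the tip at that time and along all geodesics leaving it at that time.
\end{DT}

It follows that the wave trace can be singular only at $0$ and at plus or minus the lengths of closed broken geodesics (Corollary \ref{cor:poisson}). Also, waves are observable from any open set that meets all broken geodesics within a fixed time (Corollary \ref{cor:obs}).

\subsubsection{Winding}
The wave $U(t)\delta_x$ from a point $x\in M$ lies in $\D^s$ exactly for $s<-n/2$. At a cone, the diffracted part of this wave is smoother by almost $(n-1)/2$ derivatives away from a null set of geometric rays \cite{MeWu}. At a cusp there is no such gain.

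\begin{WT}[Rough version of Theorem \ref{thm:wind}]
Let $p$ be a thin tip, let $x$ be near $p$, and let $t>d(x,p)$ be small. Then $U(t)\delta_x$ is not in $H^{-n/2}$ near any point of the sphere of radius $t-d(x,p)$ around $p$.
\end{WT}

\subsection{Main ideas}
At frequency $1/\hbar$ a cusp has several scales. For \eqref{eq:cusp} with $\kappa=2k-2$ these are $z\approx\hbar$, $z\approx\hbar^{1/k}$ and $z\approx\hbar^{1/(2k-1)}$. A general analytic surface has more. The proof of the \textbf{Diffraction Theorem} avoids all of them.
\begin{enumerate}
\item (Expulsion) By (T3), $\ip{V}{\dot\gamma}$ increases at a definite rate along every geodesic. The Morawetz multiplier $V$ turns this into a statement about waves: energy leaves the ball of radius $\rho$ around $p$ at a rate of order $1/\rho$. This uses only one derivative of the metric.
\item (A growing ball) We take $\rho=\alpha t^2$ with $\alpha$ small, and weight the energy by $e^{-1/t}$. The weight grows at the rate $1/t^2$, which the expulsion beats. Since the weight starts from zero, no initial energy enters. What remains is the flux through the boundary of the ball.
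\item (Flatness) On that boundary the weight is about $e^{-c/\sqrt r}$, which absorbs all powers of $1/r$. So the flux can be analysed with the ordinary pseudodifferential calculus. Its outgoing part has a good sign. Its incoming part is controlled by the geodesics arriving at $p$.
\end{enumerate}
For a surface, $V$ is obtained by slightly rotating the radial field. The Gau\ss{} curvature is integrable, and this allows us to spread the geodesic curvature of the circles $r=\mathrm{const}$ evenly along them.

The \textbf{Winding Theorem} is variational. Near a thin tip a path can wind around $Y$ as often as we like, at a cost smaller than the detour to the tip. Morse theory then produces infinitely many geodesics slightly shorter than the path through the tip.

\subsection{Outline of the paper}
Section \ref{sec:fund} collects basic facts on geodesics and wave front sets, and Section \ref{sec:calc} sets up the calculus. We prove the Diffraction Theorem in Section \ref{sec:diff} and the Winding Theorem in Section \ref{sec:wind}. Section \ref{sec:cor} contains the two corollaries. Appendix \ref{app} verifies admissibility for the examples.

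\subsection{Further remarks, open problems}
We leave the following questions open.
\begin{itemize}
\item (Thin necks) We treat the limit space of \cite{GrLy25}. Estimates uniform in the neck parameter would have to deal with the geodesics trapped in the waist.
\item (Focussing) For a source placed at the tip, the Focussing Theorem of \cite{GrLy25} suggests that the wave is most singular along the geodesics from the minima of $S$. We do not prove this.
\item (Higher dimensions) Does the Diffraction Theorem hold at all isolated subanalytic singularities? The condition on $\Div V$ in (T3) is a real restriction on our method.
\end{itemize}

\subsection{Related works}
Diffraction by product cones was analysed by Cheeger and Taylor \cite{ChTa}, and by general cones by Melrose and Wunsch \cite{MeWu}. The latter paper is the closest to ours, and also makes essential use of a dilation field. Its results were extended to corners \cite{Vas}, to edges \cite{MVW} and to semiclassical problems \cite{Hin}. In all of these the singularity is modelled on a cone, and the proofs use calculi adapted to that model. We know of no earlier propagation theorem for the metrics \eqref{eq:cusp} with $k>1$, or for general analytic surfaces.

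Grieser \cite{Gri} showed that an isolated analytic surface singularity is quasi-isometric to a union of cones and horns. This does not control geodesics, and Proposition \ref{prop:surf} supplies the first order information that does. The multiplier method is due to Morawetz \cite{Mor}, the commutator method to H\"ormander \cite{Hor}, and the topological input in Section \ref{sec:wind} to Serre \cite{Ser}. The corollaries follow from propagation by the arguments of \cite{DuGu,Wun} and \cite{BLR}.

\subsection{Notation}
Norms without index are $L^2$ norms, and $0<\hbar\le1$. We fix a smooth non-increasing function $\chi$ on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. A \textbf{cutoff} is a smooth function on $M$ which is constant near each tip. We write $\X$ for the sum of $\partial_t$ and the generator of the geodesic flow, acting on functions of $(t,x,v)\in\R\times SM$. Thus $\X r=\ip{\nabla r}{v}$.

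\section{Fundamentals on geodesics and wave front sets}\label{sec:fund}

\subsection{Geodesics near a tip}
By (T2), $Vr$ is comparable to $r$. By (T3), the backward flow of $V$ contracts lengths exponentially. So the diameter of $\{r\le\rho\}$ tends to zero with $\rho$. Hence $\overline M$ is the metric completion of $M$, and $d(p,\cdot)$ is comparable to $r$.

Put $\beta=\lambda/(4\sup|\nabla r|)$ and define the \textbf{escape function}
\[G(x,v)=\ip Vv-\beta r,\qquad G(p)=0.\]
We have $\X\ip Vv=\frac12(\Lie_Vg)(v,v)\ge\lambda/2$. So with $c_0=\lambda/4$ and a suitable $C_0$,
\begin{equation}\label{eq:G}
\X G\ge c_0,\qquad |G|\le C_0r,\qquad |V|\le C_0r,\qquad|\nabla r|\le C_0 .
\end{equation}
In particular, $G$ increases at rate at least $c_0$ along any broken geodesic in $E\cup\{p\}$. A geodesic leaving $p$ must therefore leave $E$ before it meets a tip again. So the times between visits to tips are bounded below.

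\begin{Lem}\label{lem:geod}
\begin{enumerate}
\item[(a)] Every sequence of broken geodesics has a subsequence converging locally uniformly to a broken geodesic.
\item[(b)] Let $F\subset\R\times SM$ be closed and invariant under the flow of $\X$. Suppose that $(t_j,x_j,v_j)\in F$, $t_j\to t_0$, $x_j\to p$ and $G(x_j,v_j)\le0$. Then $F$ contains a geodesic arriving at $p$ at time $t_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The projections to $\overline M$ are $1$-Lipschitz, so a subsequence converges. Where the limit lies in $M$ it is a geodesic, and the velocities converge too. If the limit were at $p$ at two nearby times $t<t'$, then $c_0(t'-t)\le G(\gamma_j(t'))-G(\gamma_j(t))\to0$, which is impossible.

(b) Follow the geodesic through $(t_j,x_j,v_j)$ backwards. By \eqref{eq:G} it satisfies $G\le-c_0(t_j-t)$, and hence
\[\tfrac{c_0}{C_0}(t_j-t)\le r\le r(x_j)+C_0(t_j-t).\]
So it stays in $E$ for a time independent of $j$. A subsequence converges, on an interval $[t_0-T,t_0)$, to a geodesic in $F$ on which $r\le C_0(t_0-t)$.
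\end{proof}

\subsection{Wave front sets}
Fix $f\in\D^{-\infty}$ and write
\[u(t)=U(t)f,\qquad \W^s=\{(t,\xi)\in\R\times\PP:\ \xi\in\WF^s(u(t))\}.\]
The next lemma is standard, and we indicate why the tips do not affect it.

\begin{Lem}\label{lem:wf}
Let $\varphi,\varphi'$ be cutoffs and $\psi\in C_c^\infty(0,\infty)$.
\begin{enumerate}
\item[(a)] Multiplication by $\varphi$ preserves $\D^s$. The spaces $\D^s$ and $H^s$ agree for distributions with compact support in $M$.
\item[(b)] If the supports of $\varphi,\varphi'$ have distance greater than $T$, then
\[\varphi'\psi(\hbar\sqrt\Delta)U(t)\varphi=O(\hbar^\infty)\]
between any two of the spaces $\D^s$, uniformly for $|t|\le T$. Hence $\varphi'U(t)\varphi$ maps $\D^{-\infty}$ to $\D^\infty$, smoothly in $|t|<T$.
\item[(c)] If $\psi=1$ on $[1,2]$ and $\int_0^1\|\varphi\,\psi(\hbar\sqrt\Delta)f\|^2\hbar^{-2s-1}d\hbar<\infty$, then $\varphi f\in\D^s$.
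\item[(d)] $\W^s$ is closed. Over $M$ it is invariant under the flow of $\X$. It equals there the space-time $H^s$ wave front set of $u$, where $(t,x,v)$ stands for the ray through $-dt+v^\flat$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The coefficients of $[\Delta,\varphi]$ have compact support in $M$. Interior elliptic regularity gives the claim for even $s\ge0$, and interpolation and duality give the rest.

(b) As in \cite{CGT}, write $\psi(\hbar\sqrt\Delta)U(t)$ as a superposition of the operators $\cos(t'\sqrt\Delta)$. The density is $O(\hbar^\infty)$ in the Schwartz topology away from $t'=\pm t$, and $\cos(t'\sqrt\Delta)$ propagates with speed one. The last statement follows by dyadic summation.

(c) Take $0\ne\psi_0\in C_c^\infty(1,2)$. By the spectral theorem it suffices to show
\[\psi_0(\hbar\sqrt\Delta)\,\varphi\,\big(1-\psi(\hbar\sqrt\Delta)\big)f=O(\hbar^\infty).\]
The two spectral cutoffs have disjoint supports. So, up to a constant, we may replace $\varphi$ in this estimate by its $j$-fold commutator with $\hbar^2\Delta$. That commutator is $\hbar^j$ times a semiclassical differential operator with coefficients compactly supported in $M$, and $j$ is arbitrary.

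(d) The solution $u$ of the wave equation extends holomorphically to $\operatorname{Im}t<0$. So its wave front set over $M$ contains only covectors $-\tau\,dt+\zeta$ with $\tau=|\zeta|$. It follows that $(i\partial_t-Q)u$ is smooth, where $Q$ is a properly supported pseudodifferential square root of $\Delta$ on $M$. The statements over $M$ are now H\"ormander's propagation theorem \cite{Hor} for this first order equation. Closedness at the tips follows from (a) and (b).
\end{proof}

\section{A calculus with flat symbols}\label{sec:calc}

Fix a tip $p$, a time $t_0$ and a small $\eta>0$. With $C_1=7+2C_0/c_0$ put
\[\Omega_0=\{|t-t_0|\le C_1\eta,\ r\le2\eta\},\qquad\Omega=\{|t-t_0|<(C_1+1)\eta,\ r<3\eta\}.\]
Choose $\psi\in C_c^\infty(0,\infty)$ with $\sigma\psi(\sigma)=1$ for $\sigma\in[1,2]$, and let
\[u_\hbar=\psi(\hbar\sqrt\Delta)u=\psi(i\hbar\partial_t)u,\qquad \En_\hbar=\int_\Omega|u_\hbar|^2+|\hbar\partial_tu_\hbar|^2+|\hbar\nabla u_\hbar|^2 .\]
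Then $u_\hbar$ is smooth in $t$ with values in $\D^\infty$, and $\|u_\hbar(t)\|$ is bounded by a power of $1/\hbar$. We write
\[A\preceq B\quad\text{if}\quad A\le B+C\hbar\,\En_\hbar+O(\hbar^\infty),\]
and $A\simeq B$ if this holds in both directions. The constants may depend on $\eta$ and $f$.

We use the coordinate $\varrho=1/r$ and identify functions with half-densities. By (T1), $P=\hbar^2(\partial_t^2+\Delta)$ is then a semiclassical differential operator on part of $\R_t\times\R_\varrho\times Y$, and all derivatives of its coefficients grow polynomially in $\varrho$. At the covector $-\tau\,dt+\zeta$ its principal symbol is $|\zeta|^2-\tau^2$, where $|\zeta|$ is the $g$-norm.

Let $\A^m$ be the space of symbols $a$ supported over $\Omega_0$ such that, for every $N$, $\varrho^Na$ is a standard symbol of order $m$, uniformly on $\R^2\times Y$. Multiplication by tempered functions preserves $\A^m$. We quantize with kernels supported in $|t-t'|<\eta$, $|\varrho-\varrho'|<1$, so that they are supported in $\Omega\times\Omega$. The composition formula and the sharp G\aa rding inequality \cite[Chapters 4, 9, 14]{Zwo} apply to these operators. The composition formula also applies to their products with $P$, since polynomial growth is absorbed by the decay in $\varrho$. For the same reason
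\begin{equation}\label{eq:lot}
\hbar\ip{\Op(a)u_\hbar}{u_\hbar}\simeq0\quad\text{for $a$ bounded in }\A^1 .
\end{equation}
Here and below we take real parts of such pairings.

A smooth function on $\R\times E$ or $\R\times SE$ is \textbf{flat} if it is supported over $\Omega_0$ and all its derivatives are $O(r^\infty)$. On $SE$ we use fibre coordinates given by tempered local orthonormal frames. Fix $0\le\Psi\in C_c^\infty(0,\infty)$, equal to $1$ on an open interval $J\supset\supp\psi$. For a real flat function $a$ put
\[\tilde a=a(t,x,\zeta^\sharp/|\zeta|)\,\Psi(\tau)\Psi(|\zeta|)\in\A^{-\infty},\qquad\mu(a)=\ip{\Op(\tau^2\tilde a)u_\hbar}{u_\hbar}.\]
Up to admissible errors, $\mu$ behaves like an invariant positive measure.

\begin{Lem}\label{lem:mu}
Let $a$ be real and flat.
\begin{enumerate}
\item[(a)] If $a\ge0$ then $\mu(a)\succeq0$.
\item[(b)] $\mu(\X a)\simeq0$.
\item[(c)] If $Q$ is a real quadratic form on $T^*(\R\times E)$ with flat coefficients and $a(t,x,v)=Q(-dt+v^\flat)$, then $\hbar^2\int Q(du_\hbar,d\bar u_\hbar)\simeq\mu(a)$.
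\item[(d)] If $\supp a$ is compact in $\R\times SE$ and disjoint from $\W^s$, then
\[\int_0^1|\mu(a)|\,\hbar^{-2s-1}d\hbar<\infty.\]
\end{enumerate}
\end{Lem}
\begin{proof}
Part (a) is the sharp G\aa rding inequality. Part (d) is the usual semiclassical description of the $H^s$ wave front set in a compact part of $\R\times M$, together with Lemma \ref{lem:wf}(d).

For (b) and (c) we first show that
\begin{equation}\label{eq:ell}
\ip{\Op(b)u_\hbar}{u_\hbar}\simeq0\quad\text{if $b\in\A^2$ vanishes on }\Sigma=\{\tau=|\zeta|\in J\}.
\end{equation}
Take $\Psi_1\in C_c^\infty(J)$ equal to one near $\supp\psi$, and put
\[b_2=b\,(1-\Psi_1(\tau))\,\chi\big(|\zeta|/2\langle\tau\rangle\big)\in\A^2.\]
Then $\Op(b_2)u_\hbar=O(\hbar^\infty)$, because $u_\hbar=\psi(i\hbar\partial_t)u$. The symbol $b-b_2$ vanishes on the whole cone $|\zeta|=|\tau|$, and identically near the part of the cone where $\tau\notin\supp\Psi_1$. Hence $b-b_2=(|\zeta|^2-\tau^2)b_1$ with $b_1\in\A^0$. Now \eqref{eq:ell} follows from $Pu_\hbar=0$ and \eqref{eq:lot}.

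(b) We have $\ip{[P,\Op(\tau\tilde a)]u_\hbar}{u_\hbar}=0$, also before taking real parts. There are no boundary terms, since the kernel decays rapidly in $\varrho$ and $\varrho'$. On $\Sigma$ the principal symbol of $\frac i\hbar[P,\Op(\tau\tilde a)]$ equals $2\tau^2\X a$. Apply \eqref{eq:lot} and \eqref{eq:ell}.

(c) Integration by parts writes the left side as $\ip{Fu_\hbar}{u_\hbar}$, where $F$ is a differential operator with principal symbol $Q\in\A^2$. The symbol $Q-\tau^2\tilde a$ vanishes on $\Sigma$, so \eqref{eq:lot} and \eqref{eq:ell} apply again.
\end{proof}

\section{Diffraction}\label{sec:diff}

We keep the notation of Section \ref{sec:calc} and shift time so that $t_0=\eta$. For a small constant $\alpha>0$, chosen below, define for $t>0$
\[w=e^{-1/t}\chi(t/2\eta),\qquad\theta=\chi(r/\alpha t^2),\qquad\Phi=w\theta,\]
and extend these by zero to $t\le0$. The function $\Phi$ is bounded below near $(t_0,p)$ and has bounded first derivatives. Also $w'\le w/t^2$. On the support of $w\,d\theta$ we have $\alpha t^2\le r\le2\alpha t^2$, hence
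\begin{equation}\label{eq:wflat}
w\le\exp\big(-\sqrt{\alpha/r}\,\big).
\end{equation}
So $w\,d\theta$ has flat coefficients. Finally, let
\[Z=\Lambda t^2\partial_t+V,\qquad\Lambda=4C_0\alpha .\]
By \eqref{eq:G}, $|V|\le\frac12\Lambda t^2$ on $\supp\Phi$.

\subsection{The energy in a growing ball}
\begin{Lem}\label{lem:mor}
There are $\alpha,c>0$, independent of $\eta$, such that
\[\frac c4\int\Phi\,|\hbar\partial_tu_\hbar|^2\preceq\mu(a_0),\qquad a_0=w\,(\X\theta)\,\big(\Lambda t^2-\ip Vv\big).\]
\end{Lem}
\begin{proof}
In this proof we write $u$ for $u_\hbar$. Let $D$ be the gradient for the Lorentzian metric $\mathbf g=-dt^2+g$, and put
\[e=|\nabla u|^2+|\partial_tu|^2,\qquad q=|\nabla u|^2-|\partial_tu|^2,\qquad\T=\Re(du\otimes d\bar u)-\tfrac12q\,\mathbf g .\]
The energy-momentum tensor $\T$ is divergence free. Integrating the divergence of $\T(\Phi Z,\cdot)$ gives
\begin{equation}\label{eq:id1}
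\int\Phi\Big(\tfrac12(\Lie_Vg)(\nabla u,\nabla\bar u)-\tfrac12q\Div V-\Lambda te\Big)+\int\T(D\Phi,Z)=0 .
\end{equation}
We also have
\begin{equation}\label{eq:id2}
\int\Phi q=-\Re\int\bar u\,\mathbf g(Du,D\Phi).
\end{equation}
The tip contributes nothing to these identities. Indeed, \eqref{eq:id2} and the part of \eqref{eq:id1} belonging to $\Lambda t^2\partial_t$ come from pairing the wave equation with $\Phi u$ and $\Lambda t^2\Phi\partial_tu$, which lie in the form domain of $\Delta$. For the part belonging to $V$, insert a factor $1-\chi(r/\rho)$. Since $|V|\le C_0r$, the extra term is at most a constant times the integral of $e$ over $\Omega\cap\{\rho\le r\le2\rho\}$. This tends to zero with $\rho$. The other terms converge because $\Lie_Vg$ is bounded, by (T3).

By (T3) there are constants $m$ and $c>0$ with $c\le\Div V-m\le\lambda-c$. Then
\[\tfrac12(\Lie_Vg)(\nabla u,\nabla\bar u)-\tfrac12(\Div V-m)q\ge\tfrac c2e .\]
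Next,
\[\T(D\Phi,Z)=-w'\theta\,\T(\partial_t,Z)+w\,\T(D\theta,Z).\]
On $\supp\Phi$, the quantity $\T(\partial_t,Z)=\frac12\Lambda t^2e+\Re(\partial_t\bar u\,Vu)$ lies between $0$ and $\Lambda t^2e$. So the first term on the right is at least $-\Lambda\Phi e$. Inserting all this into \eqref{eq:id1}, and using $t\le1$, we find
\[\Big(\frac c2-2\Lambda\Big)\int\Phi e\le\frac m2\int\Phi q-\int w\,\T(D\theta,Z).\]
Choose $\alpha$ so that $2\Lambda\le c/4$, and multiply by $\hbar^2$. By \eqref{eq:id2}, $\hbar^2\int\Phi q\simeq0$. The expression $-w\,\T(D\theta,Z)$ is a quadratic form in $du$ with flat coefficients, and its value at $-dt+v^\flat$ is $a_0$. So Lemma \ref{lem:mu}(c) finishes the proof.
\end{proof}

\subsection{The incoming flux}
\begin{Lem}\label{lem:flux}
If $\eta$ is small, there are a constant $C$ and a flat function $a_2$, with compact support in $\{G\le0\}\subset\R\times SE$, such that $\mu(a_0)\preceq C\mu(a_2)$.
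\end{Lem}
\begin{proof}
We have
\[\X\theta=\frac{\chi'(r/\alpha t^2)}{\alpha t^2}\Big(\X r-\frac{2r}t\Big),\qquad 0\le\Lambda t^2-\ip Vv\le2\Lambda t^2\ \text{ on }\supp\Phi .\]
So at a point where $a_0>0$ we have $0<t<4\eta$, $r<\eta$ and $\X r<2r/t\le16\alpha\eta$. By (T2), $G=r\X r-\beta r+o(r)$. For small $\eta$ we conclude, using \eqref{eq:wflat}, that
\begin{equation}\label{eq:bad}
a_0>0\quad\Longrightarrow\quad G\le-\tfrac12\beta r\ \text{ and }\ a_0\le C\exp\big(-\sqrt{\alpha/r}\,\big).
\end{equation}

Let $\Gamma(\sigma)=\exp(-\sigma^{-1/4})$ for $\sigma>0$, and $\Gamma(\sigma)=0$ otherwise. Define
\[\vartheta=\chi\Big(1-\frac{t-G/c_0}\eta\Big)\,\chi\Big(\frac t{4\eta}\Big),\]
\[a_1=\Gamma(-G)\,\vartheta\,\chi(r/\eta),\qquad a_2=-\frac{C_0}\eta\,\Gamma(-G)\,\vartheta\,\chi'(r/\eta).\]
On the supports of $a_1$ and $a_2$ we have $r\le2\eta$ and $-\eta-2C_0\eta/c_0\le t\le8\eta$, so these supports lie over $\Omega_0$. Both functions are flat, because $G$ is tempered and $|G|\le C_0r$. The function $a_2$ is supported in $\{G\le0,\ \eta\le r\le2\eta\}$.

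By \eqref{eq:G}, $\X(t-G/c_0)\le0$, and hence $\X\vartheta\le0$. Therefore
\[a_2-\X a_1\ge c_0\,\Gamma'(-G)\,\vartheta\,\chi(r/\eta)\ge0 .\]
Where $a_0>0$ we have $\vartheta=\chi(r/\eta)=1$. Since $\Gamma'\ge\Gamma/4$ on $(0,1]$, \eqref{eq:bad} shows that the right side is there at least
\[\tfrac{c_0}4\exp\big(-(\beta r/2)^{-1/4}\big).\]
This decays more slowly than the bound for $a_0$ in \eqref{eq:bad}. So $a_0\le C(a_2-\X a_1)$ everywhere, for some $C$. Now apply Lemma \ref{lem:mu}(a) and (b).
\end{proof}

\subsection{Propagation through a tip}
\begin{Prop}\label{prop:step}
Let $s\in\R$. Suppose that $(t_0,p)\notin\W^{s-1/2}$, and that $\W^s$ contains no geodesic arriving at $p$ at time $t_0$. Then $(t_0,p)\notin\W^s$.
\end{Prop}
\begin{proof}
By Lemmas \ref{lem:geod}(b) and \ref{lem:wf}(d), for small $\eta$ the set $\W^s$ has no point over $\Omega\cap(\R\times E)$ with $G\le0$. Lemma \ref{lem:mu}(d) then gives
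\[\int_0^1|\mu(a_2)|\,\hbar^{-2s-1}d\hbar<\infty.\]
Let $\varphi$ be a cutoff, equal to one near $p$, with $\varphi u(t_0)\in\D^{s-1/2}$. If $\eta$ is small, Lemma \ref{lem:wf}(b) shows that $(1-\varphi)u(t_0)$ contributes only $O(\hbar^\infty)$ to $\En_\hbar$. So $\En_\hbar\le C\|\psi(\hbar\sqrt\Delta)\varphi u(t_0)\|^2+O(\hbar^\infty)$, and
\[\int_0^1\hbar\,\En_\hbar\,\hbar^{-2s-1}d\hbar<\infty.\]
Put $\psi_1(\sigma)=\sigma\psi(\sigma)$, so that $i\hbar\partial_tu_\hbar=\psi_1(\hbar\sqrt\Delta)u$. Lemmas \ref{lem:mor} and \ref{lem:flux} now give
\[\int_0^1\int\Phi\,\big|\psi_1(\hbar\sqrt\Delta)u\big|^2\,\hbar^{-2s-1}d\hbar<\infty .\]
Choose a cutoff $\varphi'$, equal to one near $p$, such that $\Phi$ is bounded below on $\supp\varphi'$ for $t$ near $t_0$. By Fubini's theorem and Lemma \ref{lem:wf}(c), $\varphi'u(t)\in\D^s$ for almost every $t$ near $t_0$. Take such a $t$ very close to $t_0$ and apply Lemma \ref{lem:wf}(a), (b). This gives $p\notin\WF^s(u(t_0))$.
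\end{proof}

\begin{Thm}\label{thm:diff}
Assume that all tips are admissible. Let $f\in\D^{-\infty}$ and $s\in\R\cup\{\infty\}$. For every $t_0\in\R$ and $\xi\in\WF^s(U(t_0)f)$ there is a broken geodesic $\gamma\colon\R\to\PP$ with $\gamma(t_0)=\xi$ and
\[\gamma(t)\in\WF^s(U(t)f)\quad\text{for all }t\in\R .\]
\end{Thm}
\begin{proof}
Let $s$ be finite. Suppose $\W^s$ contains no geodesic arriving at $p$ at time $t_0$. Then neither does $\W^{s-j/2}\subset\W^s$, for any $j\ge0$. For large $j$ the set $\W^{s-j/2}$ is empty. Repeated use of Proposition \ref{prop:step} gives $(t_0,p)\notin\W^s$.

So every point of $\W^s$ at a tip is the end of an incoming geodesic in $\W^s$. By Lemma \ref{lem:wf}(d), a geodesic in $\W^s$ stays in $\W^s$ up to and including the time at which it meets a tip. The times between visits to tips are bounded below, so we obtain $\gamma$ on $(-\infty,t_0]$. For $t\ge t_0$, apply this to $\overline{u(-t)}=U(t)\bar f$; complex conjugation reverses $v$.

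Finally, $\WF^\infty$ is the closure of the union of the sets $\WF^s$ with $s$ finite. So the case $s=\infty$ follows from Lemma \ref{lem:geod}(a).
\end{proof}

\section{Winding}\label{sec:wind}

\begin{Thm}\label{thm:wind}
Let $p$ be a thin admissible tip. Let $x,x'\in E$ be sufficiently close to $p$, and put $\ell=d(x,p)+d(p,x')$. Then there is a broken geodesic $\gamma\colon[0,\ell]\to\PP$ such that:
\begin{enumerate}
\item[(a)] $\gamma$ runs from $x$ to $p$ and on to $x'$ along shortest paths;
\item[(b)] $\gamma$ is a limit of geodesics that start at $x$ and miss $p$;
\item[(c)] $\gamma(t)\in\WF^{-n/2}(U(t)\delta_x)$ for $0\le t\le\ell$.
\end{enumerate}
\end{Thm}
\begin{proof}
Every direction at $x$ lies in $\WF^{-n/2}(\delta_x)$. So (c) follows from (b) and Lemma \ref{lem:wf}(d). By Sard's theorem, Lemma \ref{lem:geod}(a) and a diagonal argument, it suffices to prove (a) and (b) when $x'$ is a regular value of $\exp_x$. We take $x,x'$ so close to $p$ that all paths of length $2\ell$ from $x$ stay in $\{r<r_0/2\}\cup\{p\}$.

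Let $\Pi$ be the space of piecewise smooth paths $[0,1]\to E$ from $x$ to $x'$. Let $\Pi_a$ be the subset where $\int|\dot c|^2\le a^2$. We use homology with coefficients in $\mathbb Z/2$, and claim that
\begin{equation}\label{eq:rank}
\sup_{a<\ell}\ \operatorname{rank}\big(H_*(\Pi_a)\to H_*(\Pi)\big)=\infty .
\end{equation}

The loop space of $Y$ has infinite-dimensional total homology. If $\pi_1(Y)$ is infinite, this holds for $H_0$. Otherwise it follows from Serre's theorem \cite{Ser} that the loop space of a closed simply connected manifold of positive dimension has non-zero homology in infinitely many degrees. Fix a metric on $Y$ and a number $R$. Then there is $L$ such that, for any $y,y'\in Y$, the paths from $y$ to $y'$ of speed at most $L$ carry an $R$-dimensional subspace of the homology of the path space. To see this, represent $R$ independent classes by compact families of piecewise geodesic loops, and attach shortest segments to $y$ and $y'$.

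Take shortest paths from $x$ and from $x'$ to $p$, and stop them where they first reach $r=\rho$. This saves a length of at least $2\rho/C_0$. Join their end points by paths in $\{\rho\}\times Y$. The resulting map from the path space of $Y$ to $\Pi$ is a homotopy equivalence. Since $p$ is thin, it sends paths of speed at most $L$, after a fixed reparametrisation of the three pieces, to paths of speed at most
\[\ell-2\rho/C_0+L\,o(\rho).\]
This is less than $\ell$ for small $\rho$, which proves \eqref{eq:rank}.

A path from $x$ to $x'$ of length at most $a<\ell$ stays at distance at least $(\ell-a)/2$ from $p$. So the paths in $\Pi_a$ lie in a compact subset of $E$, and ordinary Morse theory applies \cite[Theorem 16.3]{Mil}. It says that $\Pi_a$ has the homotopy type of a finite complex with one cell for each geodesic in $\Pi_a$. By \eqref{eq:rank} there are infinitely many geodesics from $x$ to $x'$ of length less than $\ell$.

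These geodesics cannot accumulate at a geodesic in $M$, because $x'$ is a regular value. So a sequence of them approaches $p$, and then their lengths tend to $\ell$. By Lemma \ref{lem:geod}(a) a subsequence converges to a broken geodesic from $x$ through $p$ to $x'$ of length $\ell$. Both of its pieces must be shortest paths.
\end{proof}

\begin{Rem}
Suppose that the geodesics starting at the thin tip $p$ foliate a punctured neighbourhood of it. This holds for warped products, and for the cusps with constant $S$ in \cite{GrGr}. Then Theorems \ref{thm:diff} and \ref{thm:wind} determine the singularities completely. For $x$ near $p$, small $t>0$ and every $s\ge-n/2$, the set $\WF^s(U(t)\delta_x)$ consists of exactly the end points of the broken geodesics of length $t$ from $x$.
\end{Rem}

\section{The wave trace and observability}\label{sec:cor}

\begin{Cor}[Poisson relation]\label{cor:poisson}
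The spectrum of $\Delta$ is discrete, and $\Tr U(t)$ is a tempered distribution. It is smooth near every $t_0\ne0$ such that $|t_0|$ is not a period of a closed broken geodesic.
\end{Cor}
\begin{proof}
By (T3), $\Div V\ge n\lambda/2$. So $\Div(r^{-2\nu}V)\ge c\,r^{-2\nu}$ for small $\nu>0$. Integration by parts gives $\|r^{-\nu}f\|\le C\|\nabla f\|$ for $f\in C_c^\infty(E)$. Hence a function $f$ in the spectral subspace $\Delta\le\sigma^2$, $\sigma\ge1$, has at most half of its norm in the sets $\{r<c\sigma^{-1/\nu}\}$. By (T1), the rest of $M$ is covered with bounded overlap by $O(\sigma^N)$ coordinate cubes whose Poincar\'e constants are much smaller than $1/\sigma$. If $f$ has mean zero on all these cubes then $f=0$. So the spectral subspace has dimension $O(\sigma^N)$, which proves the first two claims.

No broken geodesic satisfies $\gamma(0)=\gamma(t_0)$. By Lemma \ref{lem:geod}(a) there are an open interval $I\ni t_0$ and a finite open cover $(\mathcal U_j)$ of $\PP$ such that no broken geodesic lies in the same $\mathcal U_j$ at time $0$ and at a time in $I$. Refining the cover, write $1=\sum B_j$ modulo smoothing operators. Here $B_j$ is either a cutoff near a tip or a compactly supported pseudodifferential operator of order zero, and is microsupported in $\mathcal U_j$. Choose $B_j'$ of the same kind with $B_j(1-B_j')$ smoothing. Modulo a smooth function,
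\[\Tr U(t)=\sum_j\Tr\big(B_j'U(t)B_j\big).\]
By Theorem \ref{thm:diff} and Lemma \ref{lem:wf}(b), (d), the operator $B_j'U(\cdot)B_j$ maps each $\D^{-N}$ to $C^\infty(I;\D^N)$. It does so continuously, by the closed graph theorem. The polynomial eigenvalue bound now shows that its trace is smooth on $I$.
\end{proof}

\begin{Cor}[Observability]\label{cor:obs}
Let $\mathcal U\subset M$ be open, and suppose that every broken geodesic passes over $\mathcal U$ at some time in $(0,T)$. Then there is $C$ with
\[\|f\|^2\le C\int_0^T\|U(t)f\|^2_{L^2(\mathcal U)}\,dt\qquad\text{for all }f\in L^2(M).\]
\end{Cor}
\begin{proof}
If $f\in\D^{-1}$ and $u\in L^2((0,T)\times\mathcal U)$, then $\W^0$ is empty by Theorem \ref{thm:diff}, so $f\in L^2$. The closed graph theorem gives the estimate with an additional term $C\|f\|^2_{\D^{-1}}$ on the right. The inclusion $L^2\subset\D^{-1}$ is compact, so it remains to show that $u=0$ on $(0,T)\times\mathcal U$ implies $f=0$. Such $f$ form a finite-dimensional space. By Theorem \ref{thm:diff} it lies in $\D^\infty$, so it is invariant under $\sqrt\Delta$. If it were non-zero it would contain an eigenfunction vanishing on $\mathcal U$, contradicting unique continuation.
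\end{proof}

\appendix
\section{Examples}\label{app}

\subsection{Cusps}
\begin{Prop}
Let $g_0=dr^2+W(r)^2h_0$, where $W>0$ is tempered and $rW'/W\to k\in(0,\infty)$. Let $g$ be a tempered metric such that $g-g_0$ and $\Lie_{r\partial_r}(g-g_0)$ tend to zero in the $g_0$-norm as $r\to0$. Then the tip is admissible, and it is thin if $k>1$. This applies to \eqref{eq:cusp} for all real $k,\kappa>0$.
\end{Prop}
\begin{proof}
Take $V=r\partial_r$. Since $W\ge r^N$ for some $N$, (T1) holds. Since $\nabla r=\partial_r+o(1)$, (T2) holds. Moreover
\[\Lie_Vg=2\,dr^2+2kW^2h_0+o(1),\qquad\Div V\to1+(n-1)k,\]
which gives (T3). If $k>1$ then $W=o(r)$. For \eqref{eq:cusp} take $r=z$, $W=z^k$ and $h_0=h|_{z=0}$. Both errors are then $O(z^\kappa+z^k+z)$.
\end{proof}

\subsection{Analytic surfaces}
\begin{Prop}\label{prop:surf}
Let $\mathcal Z\subset\R^N$ be a closed subanalytic set such that $\mathcal Z\setminus\{0\}$ is a smooth surface near $0$. Then each end of $\mathcal Z\setminus\{0\}$ at $0$ is admissible, with $r=|x|$. More precisely, there are $k\ge1$ and an orthonormal frame in which $\nabla V\to\operatorname{diag}(1,k)$. The tip is thin if the length $W(r)$ of the level curve $Y_r$ is $o(r)$.
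\end{Prop}

We work in a small ball, and \emph{subanalytic} means globally subanalytic. We use the following standard facts; see \cite{DrMi} for the first two.
\begin{enumerate}
\item[(S1)] Derivatives of subanalytic functions are subanalytic. A continuous subanalytic function on the end is $O(r^{-N})$. A bounded subanalytic function $F(r)$ satisfies $rF'(r)\to0$. A subanalytic arc $c(r)$ with $|c(r)|=r$ is smooth for small $r>0$, and $|c'|\to1$.
\item[(S2)] The members of a bounded subanalytic family of sets of dimension $d$ have uniformly bounded $d$-volume.
\item[(S3)] The integral of a subanalytic function over $Y_r$, as a function of $r$, is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{CLR}. So rational expressions in such integrals and $r$ have limits in $[-\infty,\infty]$ as $r\to0$.
\end{enumerate}

\begin{proof}
\noindent\textbf{Curvature bounds.}
By (S1) and the curve selection lemma, $A=1/|\nabla r|\to1$. So each end $E$ is a cylinder foliated by circles $Y_r$. Let $e_1=A\nabla r$, and let $e_2$ be a unit tangent field of the circles. Denote the dual frame by $\sigma^1,\sigma^2$, and let $\omega=\ip{\nabla e_1}{e_2}$ be the connection form. Then $\kappa_g=\omega(e_2)$ is the geodesic curvature of $Y_r$. With $K$ the Gau\ss{} curvature,
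\begin{equation}\label{eq:struct}
d\sigma^2=\sigma^1\wedge\omega,\qquad d\omega=-K\,\sigma^1\wedge\sigma^2 .
\end{equation}

Apply (S2) to the curves $Y_r/r$, to the graphs of $e_2$ over $Y_r$, and to the graph of the Gau\ss{} map of $E$. We find that $W=O(r)$, that the space curves $Y_r$ have bounded total curvature, and that $\int_E|K|<\infty$. Also $W\ge\operatorname{diam}Y_r\ge r^N$ for some $N$. The function $\Xi(r)=\oint_{Y_r}|K|A\,ds$ is integrable, so (S3) gives
\begin{equation}\label{eq:Xi}
r\,\Xi(r)\to0 .
\end{equation}
Evaluating the Hessian of $r^2/2$ on $e_2$ gives
\[\kappa_g=\frac Ar\big(1+\ip{x}{\mathrm{II}(e_2,e_2)}\big).\]
The normal component of $x$ has length $r\sqrt{1-A^{-2}}=o(r)$, and $|\mathrm{II}(e_2,e_2)|$ is at most the curvature of the space curve $Y_r$. Hence
\begin{equation}\label{eq:kg}
\oint_{Y_r}\Big|\kappa_g-\frac1r\Big|\,ds\to0 .
\end{equation}

\noindent\textbf{Coordinates.}
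Choose a subanalytic arc $c(r)\in Y_r$. Let $s$ be arc length along $Y_r$ from $c(r)$, and let $y=s/W\in\R/\mathbb Z$. Then $(r,y)$ are product coordinates on $E$. In the coordinates $(r,s)$ we have $\sigma^1=A\,dr$ and $\sigma^2=ds-B\,dr$ for some function $B$. By \eqref{eq:struct}, $\partial_sB=A\kappa_g$. On the arc, $A^2+B^2=|c'|^2\to1$, so $B(r,0)\to0$. The curves $s=0$ and $s=W(r)$ coincide, which gives
\begin{equation}\label{eq:Wprime}
W'=B(r,W)-B(r,0).
\end{equation}
Now \eqref{eq:kg} yields $B=s/r+o(1)$ for $0\le s\le W$, and $W'=W/r+o(1)$. Therefore
\begin{equation}\label{eq:dy}
W\,dy=\sigma^2+(B-yW')\,dr=\sigma^2+o(1).
\end{equation}

\noindent\textbf{Rotating the frame.}
Put
\[\Theta(r)=\oint_{Y_r}\kappa_g\,ds,\qquad\alpha(r,s)=\int_0^s\Big(\frac\Theta W-\kappa_g\Big)ds' .\]
Then $\alpha$ is a function on $E$, and $\alpha\to0$ by \eqref{eq:kg}. Let $\hat e_1,\hat e_2$ be the frame rotated by the angle $\alpha$, with dual frame $\hat\sigma^1,\hat\sigma^2$. Its connection form $\hat\omega=\omega+d\alpha$ satisfies $\hat\omega(e_2)=\Theta/W$. So
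\[\hat\omega=\Theta\,dy+a\,dr\]
for some function $a$ on $E$. By \eqref{eq:struct}, $\partial_sa=KA+\Theta'/W$. Integrating over $Y_r$ gives $|\Theta'|\le\Xi$. Hence $a$ varies by at most $2\Xi(r)$ on $Y_r$. On the arc, where $y=\alpha=0$, (S1) gives
\[a=\omega(c')=\Big\langle\frac d{dr}e_1(c(r)),\,e_2\Big\rangle=o(1/r).\]
With \eqref{eq:Xi} we get $a=o(1/r)$ everywhere. By \eqref{eq:dy},
\begin{equation}\label{eq:omega}
r\hat\omega=\frac{r\Theta}W\big(\hat\sigma^2+o(1)\big)+o(1).
\end{equation}

By (S3), $k=\lim r\Theta/W$ exists in $[-\infty,\infty]$. The flux of $\hat e_1$ through $Y_r$ is $F=\oint\cos\alpha\,ds\sim W$. Since $\Div\hat e_1=\hat\omega(\hat e_2)$, the divergence theorem gives $F'=\oint A\,\hat\omega(\hat e_2)\,ds$. So $rF'/F\to k$ by \eqref{eq:omega}. From $r^N\le W\le Cr$ we conclude that $1\le k\le N$.

Now put $V=r\hat e_1$. Then $V-r\nabla r=o(r)$ and
\[\nabla V=dr\otimes\hat e_1+r\hat\omega\otimes\hat e_2=\hat\sigma^1\otimes\hat e_1+k\,\hat\sigma^2\otimes\hat e_2+o(1).\]
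This proves (T2) and (T3).

\noindent\textbf{Temperedness.}
Consider the smallest algebra of functions on $\{0\le s\le2W(r)\}$ that contains the smooth subanalytic functions on $E$ and is closed under $\int_0^s$. Its elements are $O(r^{-N})$, and it contains $B$. It is closed under $\partial_s=e_2$ and $\partial_r=Ae_1-Be_2$, because $\partial_r$ commutes with $\int_0^s$. By \eqref{eq:Wprime} and induction, $W$ is tempered, and so is $1/W$. It follows that $A^{\pm1}$, $B$, $\Theta$ and $\alpha$ have polynomially bounded derivatives in $(r,y)$ for $0\le y\le2$. This gives (T1). Finally, $g$ restricts to $W^2dy^2$ on $Y_r$, which gives the statement on thinness.
\end{proof}

\subsection{Weighted homogeneous singularities}
\begin{Prop}
Let $\mathcal Z\subset\R^N$ be closed and invariant under $x_i\mapsto\sigma^{\nu_i}x_i$ for $\sigma>0$, where all $\nu_i>0$. Suppose that $\mathcal Z\setminus\{0\}$ is a submanifold of codimension $d$, and that $d\,(\nu_{\max}-\nu_{\min})<2\nu_{\min}$. Then each end at $0$ is admissible.
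\end{Prop}
\begin{proof}
Take $r^2=\sum\nu_ix_i^2$. The field $V=\sum\nu_ix_i\partial_i$ is tangent to $\mathcal Z$ and equals $r\nabla r$. Also $\nu_{\min}\le|\nabla r|^2\le\nu_{\max}$, so (T2) holds. The orbits of $V$ give a product structure, and (T1) holds because the dilations are given by powers of $\sigma$. We have $\Lie_Vg=2\sum\nu_i\,dx_i^2\ge2\nu_{\min}\,g$. Finally, $\Div V$ is $\sum\nu_i$ minus the trace of $\operatorname{diag}(\nu_i)$ on the normal space. So it varies by at most $d\,(\nu_{\max}-\nu_{\min})$, which gives (T3).
\end{proof}

For the hypersurface $\sum z_i^{a_i}=0$ we have $d=2$ and weights $1/a_i$, so the condition reads $\max a_i<2\min a_i$.

\end{document}
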